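\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\eps{\epsilon}
\def\la{\lessapprox}
\def\vt{\vartheta}
\def\cM{\mathcal M}
\def\cZ{\mathcal Z}
\def\cC{\mathcal C}
\def\cR{\mathcal R}
\def\inn{\mathrm{in}}
\def\out{\mathrm{out}}
\newcommand{\av}[1]{[\![#1]\!]}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title[Soliton resolution for double sine-Gordon]{Soliton resolution below the four-kink threshold\\ for the double sine-Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove soliton resolution for the double sine-Gordon equation with small positive vacuum mass, in a range of energies that includes kink-antikink collisions. Every solution of even degree whose energy lies a fixed amount below that of four kinks decomposes into at most two moving kinks and a radiation term that decays uniformly. No smallness, symmetry or spatial decay is assumed of the data. The main step is a Liouville theorem, which rules out breathers and pairs of kinks held apart by trapped radiation.
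\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Assumptions and main theorem}
Our subject is the double sine-Gordon equation on the line,
\begin{equation}\label{eq}
\phi_{tt}-\phi_{xx}+W'(\phi)=0,\qquad W(\phi)=m^2(1-\cos\phi)+(1-\cos\phi)^2 .
\end{equation}
After affine changes of variables, this is the non-integrable model of \cite{CPS} with coupling $\eta_0\in(-\frac14,0)$, where $m^2=(1+4\eta_0)/(2|\eta_0|)$. The vacua are the points of $2\pi\Z$, and near each of them \eqref{eq} is a cubic Klein-Gordon equation of mass $m$. The kink $H:\R\to(0,2\pi)$ and its energy $M$ are given by
$$
\cot\frac{H(x)}2=-\frac{\sqrt{2+m^2}}{m}\sinh(mx),\qquad M=\int (H')^2 .
$$
Since $W'$ is Lipschitz, data of finite energy $E=\int \frac12(\phi_t^2+\phi_x^2)+W(\phi)$ generate global solutions. The energy and the degree $(\phi(+\infty)-\phi(-\infty))/2\pi$ are conserved. Fix $\alpha\in(0,1)$.

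\begin{assumption}\label{A}
Either the degree is even and $E\le(4-\alpha)M$, or the degree is odd and $E\le(3-\alpha)M$.
\end{assumption}

\begin{thm}\label{main}
There is $m_0=m_0(\alpha)>0$ with the following property. Let $0<m<m_0$, and let $\phi$ be a solution of \eqref{eq} satisfying Assumption \ref{A}. Then there exist $J\in\{0,1,2\}$ and, for $1\le i\le J$, signs $\iota_i$, velocities $\nu_i\in(-1,1)$ and $C^1$ functions $y_i$ such that, with $\gamma_i=(1-\nu_i^2)^{-1/2}$,
\begin{align*}
\phi(t,x)&=\phi(-\infty)+\sum_{i}\iota_iH\big(\gamma_i(x-y_i(t))\big)+r_0(t,x),\\
\phi_t(t,x)&=-\sum_i\iota_i\nu_i\gamma_iH'\big(\gamma_i(x-y_i(t))\big)+r_1(t,x).
\end{align*}
As $t\to+\infty$ we have $\dot y_i\to\nu_i$, $y_2-y_1\to\infty$ if $J=2$, and
$$
\|r_0(t)\|_{L^\infty(\R)}\to0,\qquad \sup_{|z|\le\nu t}\|(r_0,r_1)(t)\|_{(H^1\times L^2)(z-1,z+1)}\to0\quad\text{for every }\nu<1 .
$$
\end{thm}

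A kink and an antikink with velocities $\pm\nu$ have energy $2M(1-\nu^2)^{-1/2}$. So for any $\nu_0<\sqrt3/2$ and $m$ small, the theorem covers all collisions at speeds up to $\nu_0$. Such a pair either annihilates completely into radiation or eventually separates forever. The theorem also shows that every solution of degree zero with $E<2M$ converges uniformly to a vacuum, and that every time-periodic solution satisfying Assumption \ref{A} is static.

The result falls short of the full soliton resolution conjecture in three ways. The constant $m_0$ comes from compactness and is not effective. We obtain no decay rate and no asymptotic profile for the radiation. Finally, the energy restriction is used to exclude clusters of three or more kinks, which our argument does not treat.

\subsection{Relation to \cite{GPZ}}
Germain, Pusateri and Zhang \cite{GPZ}, following \cite{GP}, prove sharp decay and modified scattering for small localized solutions of Klein-Gordon equations with a potential. Their application to scalar fields is the stability, on the whole line, of double sine-Gordon kinks under small odd perturbations. Behind that work lies the question of the global-in-space behavior of scalar fields for large times. Theorem \ref{main} answers it, without rates, for large data whose evolution may create or destroy kinks.

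A mechanism in \cite{GPZ} is that a generic potential reflects slow waves, which improves local decay. With two kinks, this reflection becomes the main obstacle. The kinks form a cavity, and the pressure of trapped waves can balance their attraction for a very long time. Most of our proof shows that such a cavity must leak.

\subsection{Background}
Small perturbations of one kink have been studied extensively. Local asymptotic stability in the energy space is proved in \cite{KMM} for odd perturbations of the $\phi^4$ kink. It is proved without symmetry in \cite{KMMV}, for a class of models that includes \eqref{eq}, and in \cite{CLY} for kinks with an internal mode. For dispersive estimates see \cite{GP,GPZ,CDKP}. Solutions with several kinks are understood in special regimes, such as the kink clusters of minimal energy \cite{JKL,JL} and slow kink-kink collisions in the $\phi^6$ model \cite{Mou}. For small breathers see \cite{GGSZ,KM}.

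Soliton resolution is known for the integrable sine-Gordon equation with generic weighted data \cite{CLL}, for damped Klein-Gordon equations \cite{CMY}, and for energy-critical wave equations with symmetry, beginning with \cite{DKM}. I know of no earlier result that describes all solutions of an undamped, non-integrable scalar field equation with massive vacua above the energy of two kinks.

The reduction to a Liouville theorem follows the strategy of \cite{MM,DKM}. The virial identities are in the spirit of \cite{KMM}, and the Darboux transformation is the one used in \cite{KMMV}. Treating $x$ as the evolution variable is classical in the study of breathers \cite{Coron,GGSZ}. We also use Bogomolny's identity, the Lorentzian analogue of Modica's function \cite{Modica}, convexity arguments reminiscent of \cite{Graf}, and weighted ODE energies as in \cite{Dat}. I have not seen elsewhere the approximate convexity of Lemma \ref{convex} or the nonlinear monotonicity formula \eqref{mono}.

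\subsection*{Notation}
We write $\Box=\partial_t^2-\partial_x^2$ and $\jp{x}=(1+x^2)^{1/2}$. Throughout, $0\le m\le1$ and $E\le100$, and the constants $c,C>0$ are uniform in this range. Where $\phi$ is close to a vacuum, $u$ denotes its deviation from that vacuum. The \emph{sideways} Cauchy problem is \eqref{eq} with data on a vertical segment. It is well posed, with propagation speed one.

\subsection{Organization of the article}
Section \ref{S2} reduces Theorem \ref{main} to the Liouville theorem, Proposition \ref{liouville}. Section \ref{S3} describes the tails of non-radiating solutions and settles the case $m=0$. In Section \ref{S4} we deduce that a counterexample with small $m$ consists of one or two slow kinks and a field of amplitude at most $m^{1-o(1)}$. Section \ref{S5} states the main estimates on the forces acting on these kinks, Proposition \ref{force}, and derives a contradiction from them. These estimates are proved in Sections \ref{S6} and \ref{S7}.

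\section{The stress potential and the reduction to a Liouville theorem}\label{S2}

\subsection{Approximate convexity}
The energy density, momentum density and pressure,
$$
e=\tfrac12(\phi_t^2+\phi_x^2)+W(\phi),\qquad j=-\phi_t\phi_x,\qquad p=e-2W(\phi),
$$
satisfy $e_t+j_x=0$ and $j_t+p_x=0$. Hence there is a Lipschitz function $\Phi$, the analogue of Airy's stress function, with
$$
\Phi_x=\int_{-\infty}^xe,\qquad \Phi_t=-\int_{-\infty}^xj,\qquad \Phi_{tt}=p .
$$
Fix $e_0>0$ so small that, on any interval of length at least $1$ and energy at most $e_0$, the field is close to one vacuum and $G(u):=\frac12uW'(u)-W(u)\ge u^4/10$. In such a region,
\begin{equation}\label{virial}
(\partial_t+\nu\partial_x)^2\Phi=(u_x+\nu u_t)^2+(1-\nu^2)\big(G(u)+\tfrac14\Box(u^2)\big).
\end{equation}
Let $\rho$ be the fourth power of a bump function, normalized to have integral one, and adapted to a rectangle of duration $R$ and width $\ell\le R$ in such a region. Then $|\Box\rho|\lesssim\ell^{-2}(\rho/R\ell)^{1/2}$. By Young's inequality, for $|\nu|\le1$,
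\begin{equation}\label{virial2}
\iint\rho\,(\partial_t+\nu\partial_x)^2\Phi\ge-C\ell^{-4},\qquad
\iint\rho\,p\ge c\iint\rho\,(u_x^2+u^4)-C\ell^{-4}.
\end{equation}
The next lemma holds regardless of how large the solution is along the line.

\begin{lem}\label{convex}
Let $|\nu|\le1$ and $f(t)=\Phi(t,x_0+\nu t)$. On every interval of length $R\ge1$, $f$ exceeds its affine interpolant by at most $CR^{2/5}$.
\end{lem}

\begin{proof}
Let the interval be $[0,R]$. Let $\ell=R^{2/5}$, and let $\rho$ be as above, supported in $[-\ell,\ell]^2$. Then $|\Phi*\rho-\Phi|\lesssim\ell$. Let $\Psi(t,y)$ be $(\Phi*\rho)(t,x_0+\nu t+y)$ minus the affine function of $t$ that makes $\Psi(0,0)=\Psi(R,0)=0$. For a large constant $K$, the function
$$
\Psi(t,y)-200\sqrt{y^2+K^2\ell^2}-K\ell^{-4}t(R-t)
$$
attains its maximum on $[0,R]\times\R$. Suppose that it does so at an interior point.

The second difference of $\Psi$ in $y$ with step $20\ell$ is then at most $C\ell/K$. This difference is the integral of $e*\rho$ against a tent of height $20\ell$. By finite speed of propagation, the energy within distance $5\ell$ of the point is at most $C/K$ at all times within $\ell$ of it. So \eqref{virial2} gives $\Psi_{tt}\ge-C\ell^{-4}$, whereas maximality gives $\Psi_{tt}\le-2K\ell^{-4}$.

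The maximum is therefore attained at $t\in\{0,R\}$, where the function is negative. Thus $\Psi(t,0)\lesssim\ell+R^2\ell^{-4}\lesssim R^{2/5}$.
\end{proof}

Applying the lemma on dyadic scales shows that $f(t)/t$ has limits as $t\to\pm\infty$, and that for $R\ge1$ and $R'\in2^{\mathbb N}R$,
\begin{equation}\label{slopes}
\frac{f(t)-f(t-R')}{R'}-CR^{-3/5}\le\frac{f(t+R)-f(t)}R\le\frac{f(t+R')-f(t)}{R'}+CR^{-3/5}.
\end{equation}

\begin{df}
A solution is \emph{non-radiating} if $\Phi(t,0)+\Phi(-t,0)=o(t)$ as $t\to\infty$.
\end{df}

For such a solution all vertical lines have the same asymptotic slope, in both time directions. Let $R'\to\infty$ in \eqref{slopes} and then $x_0\to\mp\infty$. This shows that the slope is zero and that $\int j=0$. Hence
\begin{equation}\label{nonrad}
|\Phi(t,x)-\Phi(t',x)|\le C\jp{t-t'}^{2/5}.
\end{equation}

\begin{lem}\label{limits}
Let $\phi_n$ be solutions with masses $m_n\to m$, and let $\nu_n\to\nu$ in $[-1,1]$. Suppose that for all $(t,x)$ and $R\ge1$,
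$$
\limsup_n\big(\Phi_n(t+R,x+\nu_nR)+\Phi_n(t-R,x-\nu_nR)-2\Phi_n(t,x)\big)\le CR^{2/5}.
$$
Then, modulo $2\pi$, a subsequence converges locally uniformly to a solution $\phi^*$. If $|\nu|=1$, then $\phi^*$ is a vacuum. If $|\nu|<1$, the convergence also holds locally in the energy norm, and $\phi^*$ is the boost with velocity $\nu$ of a non-radiating solution of energy at most $E(\phi^*)$.
\end{lem}

\begin{proof}
The energy bound gives $\phi^*$, with stress potential $\Phi^*$, and a limit $\Phi^\sharp$ of $\Phi_n-\Phi_n(0,0)$. With $d_n=\phi_n-\phi^*$, we have in the sense of distributions
$$
(\partial_t+\nu\partial_x)^2(\Phi^\sharp-\Phi^*)=\lim_n\tfrac14\sum_\pm(1\pm\nu)^2(\partial_td_n\pm\partial_xd_n)^2\ge0 .
$$
So $\Phi^\sharp-\Phi^*$ is convex on lines of velocity $\nu$. By the hypothesis and Lemma \ref{convex} its second differences are $O(R^{2/5})$, so it is affine on these lines.

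If $|\nu|<1$, this gives convergence in $H^1_{\rm loc}(\R^2)$, and then at fixed times by the local energy estimate. The stress potential transforms as a scalar under boosts, up to affine terms. Hence the solution in the frame of velocity $\nu$ has finite energy and is non-radiating. Its momentum is zero, so its energy is $(1-\nu^2)^{1/2}E(\phi^*)$.

If $|\nu|=1$, then $(\partial_t+\nu\partial_x)^2\Phi^*=(\phi^*_x+\nu\phi^*_t)^2$ vanishes by the same convexity argument. Thus $W'(\phi^*)=0$ and $\phi^*$ is a vacuum.
\end{proof}

\subsection{The Liouville theorem}

\begin{prop}\label{liouville}
For $0<m<m_0(\alpha)$, every non-radiating solution satisfying Assumption \ref{A} is static. It is therefore a vacuum or a translate of $\pm H$ modulo $2\pi$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main} from Proposition \ref{liouville}]
The functions $\nu\mapsto\Phi(t,\nu t)/t$ are equi-Lipschitz, so they converge uniformly on $[-1,1]$ to a convex function $\Lambda$. Let $t_n\to\infty$, $x_n\in\R$ and $\phi_n=\phi(t_n+\cdot,x_n+\cdot)$.

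If $|x_n|-t_n\to\infty$, every limit of $\phi_n$ is a vacuum, by finite speed of propagation. Otherwise we may assume $\nu_n=x_n/t_n\in[-1,1]$, after a bounded shift. Take $R'\in[t_n/4,t_n/2]$ in \eqref{slopes}. The two outer slopes are $\Lambda(\nu_n)+o(1)$, so Lemma \ref{limits} applies.

The limit satisfies Assumption \ref{A}. Indeed, if $\phi$ has even degree and $\phi^*$ has odd degree, then $\phi(t_n)$ makes a further transition far from $x_n$, so that $E(\phi^*)\le E-M$. Therefore every limit is a vacuum, or a kink or antikink of velocity $\lim x_n/t_n\in(-1,1)$.

For large $t$, the set $\{x:\phi(t,x)\in\pi+2\pi\Z\}$ is thus contained in finitely many intervals of length $o(1)$, whose mutual distances tend to infinity. Near each of them, solve $\int(\phi(t,x)-(2k+1)\pi)\chi(x-y)\,dx=0$ for $y$, where $\chi$ is an even bump function and $k$ is the appropriate integer. The implicit function theorem gives $C^1$ curves $y_1<\dots<y_J$, with $J$ constant and $\dot y_i-y_i/t\to0$.

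The measures $t\,e(t,\nu t)\,d\nu$ converge to $\Lambda''$. Hence each limit point of $y_i/t$ is an atom of $\Lambda''$ of mass at least $M$. The set of limit points is connected, so $y_i/t$ converges. The decay of $(r_0,r_1)$ follows from the description of the limits. Finally $JM\le E$ and $J$ has the parity of the degree, so $J\le2$.
\end{proof}

\section{Decay estimates for non-radiating solutions}\label{S3}

In this section $\phi$ is non-radiating and $0\le m\le1$.

\subsection{Localization of the energy}
Consider a rectangle of duration $R$ and width $Y\le R$, centered at time $t_0$, on which \eqref{virial2} applies. Suppose that $|\Phi(t,x)-\Phi(t_0,x)|\le\Delta$ there, and put $\Pi=Y^{-4}+\Delta R^{-2}$. Since $p=\Phi_{tt}$, \eqref{virial2} gives $\iint\rho u^4\lesssim\Pi$. Since $e=p+2W$, we get
\begin{equation}\label{shell0}
\iint\rho\,e\lesssim\Pi+m^2\Pi^{1/2}.
\end{equation}
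Since $e=\Phi_{xx}$, the energy smoothly localized at scale $Y$ varies in time by $O(\Delta/Y)$. So the energy in the middle half of the rectangle at time $t_0$ is
\begin{equation}\label{shell}
\lesssim Y\big(\Pi+m^2\Pi^{1/2}\big)+\Delta/Y .
\end{equation}
By \eqref{nonrad} we can always take $\Delta=CR^{2/5}$. In particular, if an interval of length $\sim Y$ has energy at most $e_0/2$ at time $t_0$, we may use any $R\le cY^{5/2}$ on its middle part. With $R=cY^{5/2}$, \eqref{shell0} shows that the time average of the energy there is
\begin{equation}\label{shellav}
\lesssim\mathfrak w(Y):=Y^{-3}+m^2Y^{-1}.
\end{equation}

\begin{lem}\label{tight}
(i) At any time, cut the line at $O(1)$ points into intervals of energy at most $e_0/2$. The energy at distance at least $Y\ge C$ from these points is $O(Y^{-1/3})$. In particular, $E=0$ if $E\le e_0/2$.

(ii) If $E>0$, choose $X(t)$ with $\int_{X(t)}^\infty e=e_0/2$. Then
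\begin{equation}\label{edge}
|X(t)-X(t')|\lesssim\jp{t-t'}^{2/5},\qquad \mathcal E(Y):=\sup_t\int_{X(t)+Y}^\infty e\lesssim\mathfrak w(Y)\quad(Y\ge1).
\end{equation}
\end{lem}

\begin{proof}
For (i), use \eqref{shell} with $R=Y^{5/3}$ and sum over dyadic shells. It follows that the energy beyond $X(t')+Y$ at time $t$ is $O(Y^{-1/3}+\jp{t-t'}^{2/5}/Y)$. This gives the first bound in (ii).

For the second bound, suppose that $\mathcal E(Y_0)\le\mathfrak w:=\mathfrak w(\ell)$ for some large $\ell$. Put $T=\ell(1+m\ell)$, so that $T^2\ell^{-4}\sim\ell\mathfrak w$. Fix $x_0\ge X(t_0)+Y_0$. For $\lambda\ge1$ put $R_\lambda=T\lambda^{5/2}$. During a time $O(R_\lambda)$ the point $X$ moves by $O(\ell^{4/5}\lambda)\ll\ell\lambda$. Hence $\Phi-Ex$ is $\mathfrak w$-Lipschitz in each variable for such times and for $x\ge x_0+\ell\lambda/2$.

Mollify at scale $\ell\lambda/4$ and use \eqref{virial2}. We find that $\Phi(\cdot,x_0+\ell\lambda)$ is convex on $|t-t_0|\le2R_\lambda$, up to an additive error
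$$
C\big(\mathfrak w\ell\lambda+R_\lambda^2(\ell\lambda)^{-4}\big)\lesssim\mathfrak w\ell\lambda .
$$
So its slope $a_\lambda$ over $[t_0,t_0+R_\lambda]$ satisfies $a_\lambda\le a_{2^{2/5}\lambda}+C\mathfrak w\ell\lambda/R_\lambda$. By \eqref{nonrad}, $a_\lambda\to0$. Summing gives $a_\lambda\le C\mathfrak w\ell\lambda/R_\lambda$, and the backward slope has the corresponding lower bound. By approximate convexity, we may thus take $\Delta=C\mathfrak w\ell(R/T)^{2/5}$ at all points beyond $X(t_0)+Y_0+\ell(R/T)^{2/5}$.

Now use \eqref{shell} with $Y=K\ell$ and $R=K^{5/3}T$, and sum over dyadic $K$. This gives
$$
\mathcal E(Y_0+K\ell)\le CK^{-1/3}\mathfrak w(\ell)\le\mathfrak w(2\ell)
$$
for a fixed large $K$. Starting from (i) and iterating, we obtain $\mathcal E(C\ell)\le\mathfrak w(\ell)$.
\end{proof}

Write $y=x-X(t)$. The energy beyond a point controls $\int_0^{|u|}\sqrt{2W}$ at that point. Therefore
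\begin{equation}\label{point}
u^2\lesssim y^{-2}+m/y\qquad(y\ge C).
\end{equation}

\subsection{Regularity and shape of the tail}

\begin{lem}\label{reg}
For $y\ge C$ and every $k$, we have $|\partial_{t,x}^ku|\le C_k(y^{-1}+m)^{k+1}(1+my)$.
\end{lem}

\begin{proof}
Center at $(t_0,X(t_0))$ and replace $u$ by $\lambda^{-1}u(t/\lambda,x/\lambda)$, where $\lambda=\min(c,\max(m,1/y))$. The equation becomes $\Box u+\tilde m^2u=-\mathcal N(u)$, with $\tilde m\lesssim1$ and $\mathcal N$ uniformly smooth and vanishing to third order. On the cone $\{x\ge\frac14,\ |t|\le4x\}$, \eqref{edge} and \eqref{point} give
$$
u^2\lesssim1/x,\qquad \iint x^{-1/2}(u^2+|\partial u|^2)\lesssim1 .
$$
We show by induction that $\iint x^{-1/2}|\partial\partial_t^ku|^2\le C_k$ on a decreasing sequence of cones containing $\{x\ge\frac12,\ |t|\le2x\}$.

Let $f$ be a difference quotient in $t$ of $\partial_t^{k-1}u$. Let $a=x^{1/2}\chi$, where $\chi=\chi_1(x)\chi_2(|t|/x)$ cuts off between two of the cones. We can arrange that $\chi_x\ge|\chi_t|$. Then
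$$
\iint\tfrac12a_x(f_t^2+f_x^2-\tilde m^2f^2)-a_tf_tf_x=\iint a f_x\,(\Box+\tilde m^2)f .
$$
There is no contribution from $x=\infty$, by the induction hypothesis. On vertical segments, Moser's inequality gives $\|\partial_t^k\mathcal N(u)\|_{L^2_t}\le C_kx^{-1}\|u\|_{H^k_t}$. Hence
$$
\iint\chi x^{-1/2}|\partial f|^2\le C_k\sum_{l\le k}\iint x^{-1/2}|\partial_t^lu|^2 ,
$$
where the last integrals are over the larger cone. This closes the induction. The equation and Sobolev's embedding give the lemma.
\end{proof}

\begin{lem}\label{tail}
If $E>0$, then $y|u|\to\sqrt2$ as $y\to\infty$ and $my\to0$, uniformly in $t$, $m$ and $\phi$.
\end{lem}

\begin{proof}
Rescale a sequence of solutions by $y$, with origin at $(t,X(t))$. A subsequence converges smoothly on $x>0$ to a solution of $u_{xx}-u_{tt}=u^3$ with $|\partial^ku|\le C_kx^{-k-1}$. We must show that $\zeta=xu$ equals $\pm\sqrt2$.

First, $x|u|+x^2|\partial u|$ cannot be smaller than a fixed $c>0$ on a whole vertical segment $|t-t_1|\le3x$. Otherwise the sideways Cauchy problem would keep the approximating solutions small beyond the point $X$. The energy to the right of $X$ would then tend to zero.

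Put $\zeta'=x\zeta_x$ and $\dot\zeta=x\zeta_t$. The equation reads $\zeta''-3\zeta'=x^2\zeta_{tt}+\zeta^3-2\zeta$. So $\mathcal L=\frac12\zeta'^2+\frac12\dot\zeta^2-\frac14(\zeta^2-2)^2$ satisfies
$$
x\partial_x\mathcal L=3\zeta'^2+\dot\zeta^2+x\partial_t(\dot\zeta\zeta').
$$
The weight $\varpi=(1+t^2+x^2)^{-3/4}$ obeys $0\le-x\varpi_x\le\frac32\varpi$ and $|x\varpi_t|\le\frac34\varpi$. Therefore $\mathcal J(x)=\int\varpi\mathcal L\,dt$ satisfies
$$
x\mathcal J'(x)\ge\int\varpi\big(\tfrac94\zeta'^2+\tfrac14\dot\zeta^2-\tfrac34|\dot\zeta\zeta'|\big)\,dt\ge c\int\varpi\,(\zeta'^2+\dot\zeta^2)\,dt .
$$
The function $\mathcal J$ is bounded and tends to $0$ as $x\to\infty$. In particular the average of the last integral over $[x,2x]$ tends to $0$ as $x\to0$.

On a box of size $\sim x$ where $\zeta'$ and $\dot\zeta$ are small on average, compactness shows that $\zeta$ is close, with its scaled derivatives, to a root of $\zeta^3=2\zeta$. The root $0$ was excluded above. Hence $\mathcal J(0+)=0$. So $\mathcal J\equiv0$, and $\zeta$ is a nonzero constant root.
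\end{proof}

\begin{lem}\label{massless}
If $m=0$, every non-radiating solution is static.
\end{lem}

\begin{proof}
If $f_{xx}-f_{tt}=h$ and $f,x\,\partial f\to0$ as $x\to\infty$ in wedges, then $f(t,x)=\frac12\iint_{|t'-t|<x'-x}h$. By \eqref{edge}, a bound $|h|\le y^{-a-2}$ then gives $|f|\le\frac{1+o(1)}{a(a+1)}y^{-a}$ as $y\to\infty$. By Lemma \ref{tail}, $W''(u)=(6+o(1))y^{-2}$.

On a time interval of length $y^2$, $u$ oscillates by $o(1/y)$. Landau's inequality on that interval gives $u_t^2\le o(1/y)(\sup|u_{tt}|+y^{-5})$. Take $f=u_{tt}$, so that $h=W''u_{tt}+W'''u_t^2$. For large $Y$, the quantity $b(Y)=\sup_{y\ge Y}y^3|u_{tt}|$ then satisfies
$$
b(Y)\le\tfrac23b(Y/2)+Y^{-2}.
$$
Hence $b(Y)\lesssim Y^{-1/2}$ and $|u_t|\lesssim y^{-9/4}$.

Next take $f=u_t$ and $a=9/4$. Since $a(a+1)>6$, we get $u_t=0$ for $y\ge Y_0$. The Cauchy data on $x=X(0)+Y$ are therefore constant for $|t|\le cY^{5/2}$. Sideways uniqueness, with $Y\to\infty$, gives $\phi_t\equiv0$.
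\end{proof}

\section{Basic a priori bounds}\label{S4}

Suppose from now on that Proposition \ref{liouville} fails. There is then a sequence $m\to0$ of positive masses, with non-static non-radiating solutions $\phi$ satisfying Assumption \ref{A}. We omit the index and pass to subsequences freely. Asymptotic notation refers to this sequence and is uniform in time.

\subsection{The kinks}
By Lemmas \ref{limits} and \ref{massless}, all translates of $\phi$ subconverge, locally in the energy norm, to static solutions. By Lemma \ref{tight}(i), these limits carry all the energy. So at every time $\phi$ is close to $N$ widely separated kinks or antikinks, and
$$
E=NM+\eta,\qquad \eta\to0 .
$$
Here $N\ne0$ by Lemma \ref{tight}(i), and $N$ has the parity of the degree. Hence $N\in\{1,2\}$.

We state all estimates for the rightmost kink; they hold for the other one by reflection. We may assume that across this kink $\phi$ passes from $2\pi$ to $0$. Put
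$$
U(y)=H(-y),\qquad g=-U',\qquad \cM(y)=\int_y^\infty g^2 .
$$
Note that $g\sim\jp y^{-2}$ for $|y|\le1/m$. Redefine $X(t)$, changing it by $O(1)$, so that $\phi(t,X(t))=\pi$.

Let $L(t)$ be the distance between the kinks. Let $u_*(t)$ be the minimum of $|u|$ between them, attained at $x_*(t)$. If $N=1$, put $L=\infty$, $u_*=0$ and $x_*=-\infty$.

Let $F(\phi)=2\sin\frac\phi2\,(m^2+2\sin^2\frac\phi2)^{1/2}$, so that $F^2=2W$. Let $\Gamma(s)=\int_0^sF$, which is comparable to $s^2(m+s)$ for small $s>0$. Set $\mathsf b=\phi_x+F(\phi)$ for $x>x_*$, and use the corresponding expression for the other kink when $x<x_*$. Bogomolny's identity reads
\begin{equation}\label{bog}
\tfrac12\int(\phi_t^2+\mathsf b^2)\,dx=\eta+2\Gamma(u_*).
\end{equation}
Define $s$ and $\mu$ by
$$
\Gamma(s)=|\eta|+\sup_t\Gamma(u_*(t)),\qquad \mu=\max(m,s).
$$
Then $s\to0$, and $s>0$ because $\phi$ is not static.

The difference $d=\phi-U(x-X)$ vanishes at $X$, is uniformly small on $x>x_*$, and solves $d_x=F(U)-F(U+d)+\mathsf b$. Outside a bounded neighborhood of $X$, the term $F(U)-F(U+d)$ has size at least $c|F(d)|$ and decreases $|d|$ as one moves away from $X$. Integrating the resulting inequalities for $|d|$ and $\Gamma(|d|)$, we get
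\begin{equation}\label{close}
|d|\lesssim\min\big(s,\ \Gamma(s)^{1/2}|y|^{1/2}\big).
\end{equation}
At $x_*$, both kink tails are therefore $O(s)$. It follows that \eqref{close} holds up to the midpoint between the kinks, and that
\begin{equation}\label{gap}
L\gtrsim1/\mu,\qquad mL\ge2\log(cm/s),\qquad |X(t)-X(t')|\lesssim\Gamma(s)^{1/2}\jp{t-t'} .
\end{equation}
The last bound uses $\|\phi_t\|_{L^2}^2\lesssim\Gamma(s)\lesssim\mu^3$.

\subsection{Regularity in time}

\begin{lem}\label{tame}
Let $\Omega=\max(m,\mu^{5/4})$. For $-c/\mu\le y\le1/\Omega$ and all $k$, we have $|\partial_t^k\phi|\le C_k\Omega^{k-C}$, with $C$ independent of $k$.
\end{lem}

\begin{proof}
Let $X(t_0)=0$ and $I_x=\{|t-t_0|\le2/\Omega+x\}$. During these times the kink moves by $O(\mu^{1/4})$. The solution is smooth in this region, by Lemma \ref{reg} and sideways propagation. Let $S(x)=\sup_{I_x}|\partial_t^k\phi|+\Omega^k$, and let $\mathsf o(x)$ be the oscillation of $\phi(\cdot,x)$ on $I_x$.

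By \eqref{point} and \eqref{close}, $|W''(\phi)|\lesssim\jp x^{-2}$ and $|W'''(\phi)|+\mathsf o\lesssim\jp x^{-1}$. The Gagliardo-Nirenberg inequalities on $I_x$ give
$$
|\partial_t^kW'(\phi)|\le\mathcal VS,\qquad \mathcal V=C\jp x^{-2}+C_k\,\mathsf o(x)\jp x^{-1}.
$$
Duhamel's formula from $x=1/\Omega$, where Lemma \ref{reg} applies, and Gronwall's lemma then give
$$
S\le C_k\Omega^k\exp\Big(C\int\jp x\mathcal V\,dx\Big).
$$
We have $C_k\mathsf o\le\jp x^{-1}$ for $|x|\le c_k/\mu$, by \eqref{close}. The same holds for $1/c_k\le x\le c_k/m$, by Lemma \ref{tail}. The remaining values of $x$ contribute $O_k(1)$ to the integral. So the exponential is at most $C_k\Omega^{-C}$.
\end{proof}

By interpolation, any function $f$ obeying the bounds of Lemma \ref{tame} on a time interval of length $1/\Omega$ satisfies
\begin{equation}\label{interp}
\sup|f_t|\le\Omega^{1-o(1)}\sup|f|+O(\Omega^\infty).
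\end{equation}
These bounds pass to $x$-derivatives, by the equation, and to smooth functions of them. Use \eqref{close} and \eqref{interp} in $d_{xx}=W'(\phi)-W'(U)+\phi_{tt}$. For $|y|\le c/\mu$ we obtain
\begin{equation}\label{slope}
\phi_x=-g\Big(1+O\big((\mu\jp y)^{3/2}+\Omega^{2-o(1)}\jp y^2\big)\Big).
\end{equation}
In particular $X$ is uniquely defined and smooth.

\subsection{Crossing the core of a kink}
Where $\phi_x\neq0$, introduce the Lorentz invariant $Q$ and the velocity $\vt$ of the level curves:
$$
Q=\phi_x^2-\phi_t^2-2W(\phi),\qquad \vt=-\phi_t/\phi_x .
$$
Note that $\dot X=\vt(t,X)$. A direct computation gives the exact system
\begin{equation}\label{Qsys}
Q_x=-2\phi_x^2\,\vt_t,\qquad Q_t=-2\phi_x^2\,\vt_x .
\end{equation}
In the next lemma, $\|\cdot\|$ is a supremum norm or a weighted $L^2$ norm in time, at fixed $x$.

\begin{lem}\label{core}
Let $1\le x_1\le1/m$ and let $\beta$ be small. Suppose that for $|x|\le x_1$,
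$$
\phi_x^2=g^2(1+O(\beta)),\qquad \|(Q_t/\phi_x^2)_t\|\le\beta x_1^{-2}\|Q\|/g^2 .
$$
Put $\mathcal Q=\|Q(x_1)\|+\|Q(-x_1)\|$ and $\cC=\|\vt_t(0)\|+\|Q(x_1)\|/\cM(x_1)$. Then
\begin{gather*}
\|Q(x)\|+\cM(x)\|\vt_t(0)\|\lesssim\min(\mathcal Q,\cC\cM(x)),\\
\big\|Q(x)-Q(x_1)-2\vt_t(0)(\cM(x)-\cM(x_1))\big\|\lesssim\beta\min(\mathcal Q,\cC\cM(x)),
\end{gather*}
and $\|\vt_t(x)-\vt_t(0)\|\lesssim\beta\cC$ for $-1\le x\le x_1$.
\end{lem}

\begin{proof}
By \eqref{Qsys},
$$
Q(x)=Q(x_1)+2\int_x^{x_1}\phi_x^2\vt_t,\qquad \|\vt_t(x)-\vt_t(0)\|\le\beta x_1^{-2}\Big|\int_0^x\|Q\|g^{-2}\Big| .
$$
For both $\psi=1$ and $\psi=\cM$ we have $\int_x^{x_1}g^2\,|\int_0^{x'}\psi g^{-2}|\,dx'\lesssim x_1^2\psi(x)$. So the expression in the second line of the lemma is
$$
O(\beta)\big(\psi(x)\sup(\|Q\|/\psi)+\cM(x)\|\vt_t(0)\|\big).
$$
Absorbing these errors gives all the claims. When $\psi=1$, the value $x=-x_1$ is used to bound $M\|\vt_t(0)\|$.
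\end{proof}

The second hypothesis of the lemma will always follow from interpolation. The resulting errors, such as $O(\Omega^\infty)$, are carried along without comment.

\begin{prop}\label{scale}
We have $s\le m^{1-o(1)}$.
\end{prop}

\begin{proof}
Otherwise $\mu=s$ and $\Omega\le\mu^{1+c_1}$ along a subsequence, for some $c_1>0$. Consider $\mu^{-1}u(t_0+t/\mu,X(t_0)+x/\mu)$, for arbitrary times $t_0$. On $x>0$ it converges smoothly to $\sqrt2/x$, by Lemma \ref{tail}.

Let $\bar L=\lim\mu L(t_0)\in(0,\infty]$. By \eqref{bog}--\eqref{gap}, the rescaled field converges on $-\bar L<x<0$ to a solution of $u_{xx}-u_{tt}=u^3$ that is infinite at the finite endpoints. Near $x=0$ the convergence is smooth and the limit is static, by \eqref{interp}. By sideways well-posedness the same holds on the whole interval.

For this static solution, $u_x^2-u^4/2=c_*\bar L^{-4}$. Here $c_*\ne0$ depends only on the relative orientation of the kinks. Apply Lemma \ref{core} with $x_1=o(1/\mu)$, where $\mu x_1\to0$ slowly. We get
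$$
2M\ddot X=c_*L^{-4}+o(\mu^4).
$$

Measure lengths in units of $1/\mu$ and times in units of $\mu^{-5/2}$. If $\mu\inf L$ stayed bounded, $L$ would subconverge to a strictly convex or strictly concave function on $\R$. By \eqref{edge}, this function would grow at most like $|t|^{2/5}$, which is impossible. Hence $\mu\inf L\to\infty$, so that $u_*=o(\mu)$ and $\ddot X=o(\mu^4)$. By \eqref{edge} again, $\dot X=o(\mu^{3/2})$.

On $|y|\le c/\mu$, Lemma \ref{core} and \eqref{Qsys} now give $Q=o(\mu^4)$ and $\vt=\dot X+o(\mu^5\jp y^5)$. Moreover $\mathsf b=(Q+\phi_t^2)/(\phi_x-F)$. Together with the convergence above, this shows that
$$
\int_{|y|\le K/\mu}(\phi_t^2+\mathsf b^2)=o(\mu^3)\qquad\text{for each fixed }K.
$$
By \eqref{shellav}, the long-time average of the energy at distance more than $K/\mu$ from the kinks is $O(\mathfrak w(K/\mu))=O(\mu^3/K)$. The sum over shells is justified by Lemma \ref{tight}(i). So \eqref{bog} gives $\eta=o(\mu^3)$. Since also $u_*=o(\mu)$, this contradicts $\Gamma(s)\sim\mu^3$.
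\end{proof}

\section{The forces on the kinks and the main proposition}\label{S5}

\subsection{Rescaling and time averages}
Replace $\phi$ by $m^{-1}\phi(t/m,x/m)$, and keep the same names for the rescaled objects. Now
\begin{gather*}
W'(u)=u+u^3+O\big(m^2(|u|^3+|u|^5)\big),\qquad M\sim m^{-3},\\
g\sim(m+|y|)^{-2}\ \ (|y|\le1),\qquad U=\frac{\sqrt2}{\sinh y}\big(1+O(m^2+m^2y^{-2})\big)\ \ (y\ge m).
\end{gather*}
Let $\sigma=s/m\le m^{-o(1)}$. Along a subsequence, one of two cases holds.
\begin{itemize}
\item[(a)] $\sigma$ is bounded below by a fixed power of $m$. We then put $\delta=m$.
\item[(b)] $\sigma=O(m^\infty)$. We then put $\delta=\sigma$, so that $m=\delta^{o(1)}$.
\end{itemize}
A quantity is \emph{negligible} if it is $O(\delta^\infty)$. \emph{All estimates below hold up to negligible terms.} We write $f_1\la f_2$ for $f_1\le\delta^{-o(1)}f_2$. For a large fixed $K$, put
$$
D=\log^2(1/\delta),\qquad \eps=\delta^{1/K^4},\qquad D_1=\eps^{-K},\qquad T=\eps^{-K^2}.
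$$
Exponents denoted $c$ and $C$ do not depend on $K$. Thus $T^{-1}D_1^C+\delta^cT^C\le T^{-1/2}$, and $e^{-cD}$ is negligible.

We have $|\partial_t^k\phi|\le C_k\delta^{-C}$ for $-\min(L/2,D^6)\le y\le1/\delta$. Near the kink and outside it, this follows from Lemmas \ref{reg} and \ref{tame}. In the rest of this range $|u|\la1$, and the bound follows from sideways energy estimates and Moser's inequality, by induction on $k$.

From \eqref{bog}--\eqref{gap} and interpolation we have
\begin{equation}\label{slow}
|d|\lesssim\sigma,\qquad L^{-1}\la1,\qquad |\dot X|\la\delta .
\end{equation}
Moreover $|\dot X|\la m^{3/2}$ in case (a), and $L\ge\log(1/\delta)$ in case (b).

For a time $t_0$, let $\rho(t)=(2T)^{-1/2}\operatorname{sech}((t-t_0)/T)$, smoothly truncated at $|t-t_0|=DT$. Define
$$
\av f=\int\rho^2f\,dt,\qquad \|f\|=\av{f^2}^{1/2}.
$$
For functions with the derivative bounds above, interpolation and Hardy's inequality give
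\begin{equation}\label{win}
\|f_t\|\la\|f\|,\quad |f(t_0)|\la T^{1/2}\|f\|,\quad |\av{f_t}|\lesssim T^{-1}\av{|f|},\quad \Big\|\int_{t_0}^tf\Big\|\lesssim T\|f\| .
\end{equation}

\subsection{The main proposition}
For finite $L$, let $U_L$ be the static solution on $[0,L]$ that takes the central values of the two kinks at the endpoints and is monotone on each half. We measure it from the middle vacuum, with sign chosen so that $U_L\ge0$ on $[0,L/2]$. For $L=\infty$ it is the kink itself.

Its pressure $p_L=\frac12(U_L')^2-W(U_L)$ is constant. It is negative for a kink-antikink pair and positive for two kinks of the same sign. The formula $L/2=\int(2W+2p_L)^{-1/2}du$ and \eqref{slow} give
\begin{equation}\label{static}
|p_L|=\delta^{o(1)}e^{-L},\qquad |U_L|+|U_L'|\la e^{-y},\qquad |U_L-U_\infty|+|U_L'-U_\infty'|\la e^{-L/2}
\end{equation}
for $\delta^{o(1)}\le y\le L/2$.

Let $\ell=\min(L/2,D)$ and $\ell_0=\max(\ell-1,\ell/2)$. If $N=1$, the inner side of the kink is its left side. For the $i$-th kink, define:
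\begin{itemize}
\item $p_i^\out$ and $e_i^\out$, the values of $p$ and $e$ at distance $D$ on the outer side;
\item $p_i^\inn$ and $e_i^\inn$, their values at distance $\ell$ on the inner side;
\item $q_i$, the integral of $e\exp(-y/D^3)$ over inner distances $\ell_0\le y\le L/2$.
\end{itemize}
We then define three functions of $t_0$:
\begin{gather*}
A^2=\av{e^{-L}}+\sum_i\av{Q(t,X_i)^2+M^2\ddot X_i^2+q_i},\\
P=M^2\sum_i|\av{p_i^\out}|,\qquad B^2=\eps A^2+\eps^{-C}P .
\end{gather*}
The quantity $A$ measures the field acting on the kinks. By interpolation, $\av{e_i^\inn}\la A^2$. Also $u_*^2\la q_i$.

\begin{prop}\label{force}
The following estimates hold for every $t_0$.

(i) $M^2\av{p_i^\out}\ge-D_1^{-1/2}A^2$ and $M^2\av{e_i^\out}\le\eps^{-C}(A^2+P)$.

(ii) If $L(t_0)\le2D^5$, then $A^2\la e^{-L}+B^2$ and $|\av{p_i^\inn}-p_L|\la AB+B^2$.

(iii) If $L(t_0)\ge D^5$, then $\sum_i\av{p_i^\inn}\ge\delta^{o(1)}A^2-\delta^{-o(1)}B^2$.
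\end{prop}

Thus, when the outer pressure is small, a short gap contains no radiation and a long gap is repulsive.

\begin{proof}[Proof of Proposition \ref{liouville} from Proposition \ref{force}]
Call a sequence of bounded time intervals $I$ \emph{admissible} if it has the following two properties, without negligible errors:
\begin{itemize}
\item $\int_IA^2\ge\delta^{C_1}|I|>0$ for some fixed $C_1$;
\item $\av{\int\phi_t^2dx}^{1/2}\le\delta^{20}\int_IA^2$ at both endpoints.
\end{itemize}

\smallskip\noindent
{\it Step 1: no subsequence has admissible intervals.} On such intervals, negligible terms and the endpoint values of momenta can be discarded in what follows.

The momentum outside distance $D$ from the $i$-th kink, oriented outwards, has derivative $p_i^\out+O(|\dot X_i|e_i^\out)$. Average this identity and integrate over $t_0\in I$. The signed integral of $\av{p_i^\out}$ is then small, and (i) bounds its negative part. We get
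\begin{equation}\label{Bsmall}
\int_IP\lesssim D_1^{-1/2}\int_IA^2,\qquad \int_IB^2\lesssim\eps\int_IA^2 .
\end{equation}

Let $E_i$, $\mathcal P_i$ and $Y_i$ be the energy, momentum and center of energy of the region between the inner and outer points of the $i$-th kink. Orient $\mathcal P_i$ and $Y_i$ outwards. Then $E_i=M(1+O(\delta))$ and $|\mathcal P_i|\la\delta M$. Put $\mathcal P=M\sum\mathcal P_i/E_i$ and $\mathsf e=\sum(e_i^\inn+e_i^\out)$. The conservation laws give
\begin{equation}\label{newton}
\dot{\mathcal P}=\sum_i(p_i^\inn-p_i^\out)+O(\delta^{1/2}\mathsf e),\qquad M\sum_i\dot Y_i=\mathcal P+O(D\mathsf e).
\end{equation}
If $N=1$, integrating the first identity contradicts (iii) and \eqref{Bsmall}.

If $N=2$, then $Y_1+Y_2=L+O(D)$. Let $\chi$ be a nondecreasing function of $Y_1+Y_2$ that passes from $0$ to $1$ on $[\frac54D^5,\frac74D^5]$. Since $\chi'\mathcal P^2\ge0$,
$$
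\frac d{dt}(\chi\mathcal P)\ge\chi\sum_i(p_i^\inn-p_i^\out)-C\delta^{1/2}\mathsf e .
$$
The function $\chi$ varies by $O(\delta^{1/2})$ on the support of $\rho$. So (iii) and \eqref{Bsmall} give
$$
\int_{I\cap\{L\ge2D^5\}}A^2\la\eps\int_IA^2 .
$$
Now integrate the first identity in \eqref{newton} and use (ii). This gives
$$
\Big|\int_{I\cap\{L\le2D^5\}}p_L\Big|\la\eps^{1/2}\int_IA^2 .
$$
The sign of $p_L$ is fixed. By \eqref{static} and (ii), we conclude that $\int_IA^2\la\eps^{1/2}\int_IA^2$, which is a contradiction.

\smallskip\noindent
{\it Step 2: $\eta$ is negligible.} By Step 1, $\limsup_{R\to\infty}R^{-1}\int_{-R}^RA^2$ is negligible. Otherwise suitable long intervals would be admissible.

Fix $k$ and put $Y=k\log(1/\delta)$. For any fixed $k'$, we have $A\le\delta^{k'}$ outside a set of times of negligible density. At such a time, if $k'$ is large, then $L\ge4Y$. By \eqref{win}, the Cauchy data along each world line are then close to those of a uniformly moving kink. The sideways Gronwall estimate loses only a factor $\delta^{-C}e^{CY}$. So $\phi$ is $\delta^k$-close in $C^1$ to that kink for $|y|\le Y+1$.

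Let $\theta$ equal $1$ within distance $Y$ of the kinks and $0$ beyond distance $Y+1$. By \eqref{virial},
$$
\int p\,dx=\int\theta\big(\phi_t^2+\tfrac12Q\big)+\int(1-\theta)\big(u_x^2+G(u)+\tfrac14\Box(u^2)\big).
$$
Take a smooth time average over $|t|\lesssim R$, and let $R\to\infty$ with the solution fixed. The left side tends to zero: use \eqref{nonrad} on $|x|\le R$ and Lemma \ref{tight} on $|x|\ge R$. The terms containing $Q$ and $\Box(u^2)$ have means $O(\delta^{k-C})$, by the previous paragraph and integration by parts. Hence
$$
\int\theta\phi_t^2+\int(1-\theta)(u_x^2+u^4)
$$
has mean $O(\delta^{k-C})$.

By Lemma \ref{tight}(i), for every $Z\ge1$,
$$
\int(1-\theta)u^2\lesssim\Big(Z\int(1-\theta)u^4\Big)^{1/2}+\delta^{-C}Z^{-1/3}.
$$
Since $e=p+2W$, it follows that $\int(1-\theta)e$ has mean $O(\delta^{ck-C})$. Near the kinks, at the times considered above, $\mathsf b=O(\dot X^2g+\delta^{k-C})$ and $u_*\lesssim\delta^k$. Taking the mean of \eqref{bog} gives $|\eta|\lesssim\delta^{ck-C}$. Here $k$ is arbitrary.

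\smallskip\noindent
{\it Step 3: conclusion.} In both cases $\sigma$ is bounded below by a power of $\delta$. By Step 2 and the definition of $s$, there is a time $t_0$ with $u_*(t_0)\gtrsim\sigma$. By \eqref{win}, $A\ge\delta^{C_2}$ on a unit interval around $t_0$, for some fixed $C_2$.

Let $I$ be the component of $\{A^2>\delta^{C_1}\}$ that contains $t_0$. It is bounded, because the mean of $A^2$ is negligible. By \eqref{bog} and Step 2, $\av{\int\phi_t^2}\la A^2$. So $I$ is admissible when $C_1$ is large. This contradicts Step 1.
\end{proof}

\section{The main exterior estimate}\label{S6}

Here we prove Proposition \ref{force}(i). We also show that, up to errors of size $B$, the force on a kink has time frequencies in $[-1,1]$.

Fix $t_0$. We work in the Lorentz frame $(t,y)$ in which $X(t_0)=\dot X(t_0)=0$, with $y>0$ on the outer side. By \eqref{slow}, on the support of $\rho$ both the change of frame and the motion of the kink displace points by at most $\delta^{1/2}$. In case (a) the displacement is at most $m^{5/4}$. The bounds on time derivatives persist, since $|\dot X|\le m$. Averaged quadratic quantities away from the core, such as $\av{p^\out}$, change by $\delta^c$ times the averaged energy nearby. This is within all the errors below. Put $v=\phi-U$.

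\subsection{Smallness of the outer field}
In case (a), apply Lemma \ref{core} with supremum norms, on an interval $|y|\le y_1$ with $y_1=m^{o(1)}$ sufficiently small. With \eqref{Qsys}, it gives $|Q|\la1$ and $|\vt|\la m^{3/2}+|y|^5$. Write $\phi=U(Z)$. Then
\begin{equation}\label{Z}
Z_y^2(1-\vt^2)=1+Q/g(Z)^2,\qquad Z(t,X(t))=0 .
\end{equation}
Hence $|Z_y-1|\la m^3+y^4$ and $|\phi_y^2/g^2-1|\la m^{1/4}+y^4$. In particular, the rescaled Lemma \ref{core} applies on $|y|\le\eps$, in the norm $\|\cdot\|$, with $\beta\la\eps^2$.

\begin{lem}\label{small}
We have $|v|+|\partial v|\le\delta^c$ for $\eps\le y\le3D_1$ in case (a), and for $-\min(L/2,D^6)\le y\le3D_1$ in case (b).
\end{lem}

\begin{proof}
By interpolation it suffices to bound $v$. Case (b) follows from \eqref{slow}. In case (a) it suffices to prove the bound at the arbitrary time $t_0$.

Put $Y=m^{-1/100}$ and $y_0=Y^{-3}$, and use averages at time scale $Y^3$ instead of $T$. On $y\ge y_0$ we may replace $U$ by $\sqrt2/\sinh y$ and $W'$ by $u+u^3$, with errors $O(m)$. By \eqref{Z}, $|v|+|v_t|+y|v_y|\la y^3$ at $y=y_0$.

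Let $\mathcal G=\frac32U^2v^2+Uv^3+\frac14v^4\ge0$ and $z=y\coth y$. The equation for $v$ gives
\begin{multline*}
\partial_y\Big(\tfrac y2(v_y^2+v_t^2-v^2)-y\mathcal G+\tfrac12vv_y\Big)-\partial_t\Big(yv_tv_y+\tfrac12vv_t\Big)\\
=v_y^2+3zU^2v^2+(z+\tfrac12)Uv^3+\tfrac14v^4\ \ge\ v_y^2-V_0v^2,
\end{multline*}
where
$$
V_0=\frac{\big(4(z-1)^2-3\big)_+}{2\sinh^2y}.
$$
For $y\le\frac32$ we have $z<1.7$, so $V_0=0$. For $y\ge\frac32$ we have $0\le z^2-y^2\le\frac34$, so $V_0\le9(y-1)^2e^{-2y}$. Thus
$$
\int yV_0\,dy\le\tfrac{117}8e^{-3}<\tfrac34 .
$$
Since $|v(y)-v(y_0)|^2\le y\int v_y^2$, the potential term is absorbed, as in Bargmann's bound.

Average in time and integrate from $y_0$ to a point of $[Y,2Y]$. By \eqref{edge}, this point can be chosen so that its boundary term is $O(1/Y)$. We obtain $\int_{y_0}^Y\|v_y\|^2\la1/Y$.

Let $\mathcal H=\int_{y_0}^\infty\frac12(v_t^2+v_y^2+v^2)+\mathcal G$. Use the last bound, Hardy's inequality and \eqref{win} for $y\le Y^{1/3}$, and use \eqref{edge} beyond. This gives $\av{\mathcal H}\la Y^{-1/3}$. The flux at $y_0$ gives $|\dot{\mathcal H}|\la y_0^5$. Hence $\mathcal H(t_0)\la Y^{-1/3}$, which bounds $v$ uniformly.
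\end{proof}

\subsection{A virial estimate away from the kink}
The next lemma is used on the outer side with $\Lambda=D_1$. It is also used on the inner side with $\Lambda=D^3$, when $L\ge D^5$. In both uses, $y$ is the distance from the kink, and integrals may be truncated at $y=D+D\Lambda$.

\begin{lem}\label{far}
Let $S=\|u\|^2$ and $b=e^{-(y-D)/\Lambda}$. Then
$$
\Lambda\av{p(D)}\ge\tfrac14S'(D)-\frac{S(D)}\Lambda+\frac c{D^2}\int_D^\infty b\,\big(\|u_y\|^2+\Lambda^{-2}\|u\|^2\big)\,dy .
$$
\end{lem}

\begin{proof}
Multiply \eqref{virial} with $\nu=0$ by $b\rho^2$ and integrate. With $z=b^{1/2}u$, we get
$$
\int b\av p\ge\int\|z_y\|^2+\tfrac14S'(D)-\frac{S(D)}{4\Lambda}-CT^{-2}\int bS .
$$
Poincar\'e's inequality on an interval of length $D\Lambda$ gives
$$
\int b\big(\|u_y\|^2+\Lambda^{-2}S\big)\lesssim D^2\int\|z_y\|^2+DS(D)/\Lambda .
$$
Since $p_y=-j_t$, we have $|\int b\av p-\Lambda\av{p(D)}|\lesssim\Lambda T^{-1}\int b\|u_t\|\|u_y\|$. The terms containing $T^{-1}$ are absorbed, by \eqref{win}.
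\end{proof}

\subsection{The transformed equation}
Let $w=v_y-(g'/g)v$ and $\mathcal N=W'(U+v)-W'(U)-W''(U)v$. Then
$$
w_{yy}=w_{tt}+(1+V)w+(\partial_y-g'/g)\mathcal N .
$$
The formula for the kink gives
$$
V=g\Big(\frac1g\Big)''-1=\frac{4\operatorname{sech}^2y}{m^2+(2+m^2)\sinh^2y}>0 .
$$
Moreover $Q=-2gw$, up to terms that are at least quadratic in $(v,\partial v)$.

Let $y_-=\eps$ in case (a). In case (b), let $y_-$ be any point of $[-\min(L/2,D^5),0]$. Put
$$
\cZ=\sup_{y_-\le y\le D}\|w\|,\qquad \Pi^2=|\av{p^\out}|+D_1^{-1}\big(\cZ^2+A^2/M^2\big).
$$
Solving the definition of $w$ for $v$ gives $\|u\|+\|u_y\|\lesssim\cZ$ at $y=D$. So Lemma \ref{far} yields
\begin{equation}\label{outer}
\av{p^\out}\ge-\delta^{-o(1)}\frac{\cZ^2}{D_1},\qquad \frac1{D_1}\int_D^{3D_1}\big(\|u_y\|^2+D_1^{-2}\|u\|^2\big)\la\Pi^2 .
\end{equation}

We also have $\|v\|+\|\partial v\|\le T^C\Pi$ on $[y_-,2D_1]$. To see this, it suffices to bound $v$ at one point near the kink. In case (b), use $\|X\|\lesssim T^2\|\ddot X\|$. In case (a), Lemma \ref{core} and \eqref{Qsys} give
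\begin{equation}\label{acc}
\|\vt_t(0)-\ddot X\|+\|\vt_t(\eps)-\ddot X\|\la\eps^2\cC .
\end{equation}
Hence $\cC\lesssim A/M+\|Q(\eps)\|$. By \eqref{Z}, $\|v(\eps)\|\le T^C\cC$. The quadratic part of $Q(\eps)$ is absorbed, by Lemma \ref{small}.

Let $\hat f(\omega,y)$ denote the Fourier transform in time of $\rho f$. For functions of $\omega$, $\|\cdot\|$ is the $L^2$ norm. The commutator with $\rho$ costs $\delta^{-o(1)}T^{-1}\|w\|$, and the nonlinearity costs $\delta^cT^C\Pi$. Therefore
\begin{equation}\label{ode}
\hat w''=(1-\omega^2+V)\hat w+\mathsf s,\qquad \sup_{y_-\le y\le2D_1}\|\mathsf s\|\le T^{-1/2}\Pi .
\end{equation}

Put $k=(\omega^2-1)_+^{1/2}$ and $\kappa=(1-\omega^2)_+^{1/2}$. By \eqref{outer} and interpolation in $y$, the mean of $\|\hat w'\|^2+D_1^{-2}\|\hat w\|^2$ over $[D_1,2D_1]$ is $\la\Pi^2$. Testing \eqref{ode} against $\hat w$ times a cutoff, for $|\omega|>1$, bounds the mean of $\|k\hat w\|^2$ as well. So there is $Y\in[D_1,2D_1]$ with
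$$
\|\hat w'(Y)\|+\|k\hat w(Y)\|\la\Pi .
$$

Let $h$ solve $h''=(V+\kappa^2)h$ with $h(Y)=1$ and $h'(Y)=0$. For $y\le Y$, put $r=-h'/h\ge0$ and $\xi=\hat w'+r\hat w$. Then $\xi'=r\xi-k^2\hat w+\mathsf s$. If $|\omega|\le1$, this gives $|\xi(y)|\le|\xi(Y)|+\int|\mathsf s|$. If $|\omega|>1$, we use instead
$$
\Big(h^{-2}\big(|\xi|^2+k^2|\hat w|^2\big)\Big)'=h^{-2}\big(4r|\xi|^2+2\operatorname{Re}(\mathsf s\bar\xi)\big),\qquad 1\le h\lesssim\eps^{-1}.
$$
On $[y_-,D]$ we conclude that
\begin{equation}\label{jost}
\|\hat w'+r\hat w\|+\|k\hat w\|\la\eps^{-1}\Pi,\qquad\text{and hence}\qquad \cZ\la\|w(y_-)\|+\eps^{-1}\Pi .
\end{equation}

\begin{proof}[Proof of Proposition \ref{force}(i)]
In case (b), take $y_-=0$. Since $A$ controls $Q(t,X)$ and $M=\delta^{-o(1)}$, we have $\|w(0)\|\la A/M+\Pi$.

In case (a), \eqref{Qsys} and $Q\approx-2gw$ give, at $y=\eps$,
\begin{equation}\label{robin}
\big\|g\,\widehat{\vt_t}+(r+|g'|/g)\hat w\big\|\le\eps^{-C}\Pi .
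\end{equation}
At this point $g\sim\eps^{-2}$, $r+|g'|/g\sim\eps^{-1}$ and $\cM\sim\eps^{-3}$. Therefore
$$
\eps\|w(\eps)\|+\|Q(\eps)\|/\cM(\eps)\lesssim\|\vt_t(\eps)\|+\eps^{-C}\Pi .
$$
With \eqref{acc}, this gives $\cC+\eps\|w(\eps)\|\lesssim A/M+\eps^{-C}\Pi$.

In both cases, insert these bounds in \eqref{jost} and absorb the term $\eps^{-C}D_1^{-1/2}\cZ$. We get
$$
\cZ^2\le\eps^{-C}\big(A^2/M^2+|\av{p^\out}|\big).
$$
Part (i) follows from this and \eqref{outer}.
\end{proof}

In case (a), put $B_0=\eps^2A+\eps^{-C}P^{1/2}$. The proof above shows that $\eps^{-C}M\Pi+\eps^2M\cC\lesssim B_0$. So \eqref{acc}, \eqref{jost}, \eqref{robin} and Lemma \ref{core} give
\begin{equation}\label{band}
M\|k\,\widehat{\ddot X}\|\la B_0,\qquad \|Q(y)-2\cM(y)\ddot X\|\la B_0\quad(|y|\le\eps).
\end{equation}

\section{The main interior estimate}\label{S7}

We keep the frame of Section \ref{S6}, but $y$ now measures distance \emph{inwards}. Let $u$ be the deviation from the middle vacuum, taken positive near the kink. With $L=L(t_0)$, we now put
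$$
v=u-U_L,\qquad S=\|v\|^2 .
$$
Let $\ell'=L/2$ when proving (ii), and $\ell'=D$ when proving (iii). The next lemma says that $S$ grows as one moves away from a kink.

\begin{lem}\label{inner}
Let $\cR^2=\sum_iS_i'(\ell')+B^2$. Then $\cR^2\gtrsim B^2$, and for each kink
\begin{equation}\label{in1}
\sup_{\ell_0\le y\le\ell'}\big(\|v\|+\|v_y\|\big)\la\cR,\qquad \|Q(t,X)\|+M\|\ddot X\|\la\cR+e^{-L/2}.
\end{equation}
In the setting of (iii), we also have $S'(D)\ge cD^{-2}S(D)-B^2$.
\end{lem}

\begin{proof}[Proof in case (a)]
Here $v$ need not be small. We only know that $|v|\la1$.

\smallskip\noindent
{\it Boundary values.} Subtract from \eqref{Z} the same equation for $U_L$, for which $Q=2p_L$ and $\vt=0$. Integrate up to $y=\eps$, using \eqref{band} and $g^2=2y^{-4}(1+O(y^2+m/y))$. The contributions of $X$ and $\vt^2$ are of lower order, because $\|X\|\lesssim T^2A/M$ and $\|\vt\|\la TA/M+(m+y)^5M\cC$. At $y=\eps$ we obtain
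\begin{equation}\label{data}
\|\eps^{-3}v-a\|+\|\eps^{-2}v_y-3a\|\la B_0,\qquad a=-\tfrac{\sqrt2}{10}(M\ddot X-p_L).
\end{equation}

\smallskip\noindent
{\it Monotonicity.} On $[\eps,\ell']$, up to an error $O(\delta^c|v|)$,
$$
v_{yy}=v_{tt}+v+3U_L^2v+3U_Lv^2+v^3 .
$$
Let $h$ now solve $h''=3U_L^2h$ with $h(\eps)=\eps^3$ and $h'(\eps)=3\eps^2$. Put $r=h'/h$, so that $r'=3U_L^2-r^2$. We have $h\la1$. Since $U_L$ is nonnegative and nonincreasing, the inequality
\begin{equation}\label{ricc}
r\ge\sqrt3\,U_L
\end{equation}
propagates from $y=\eps$ to $y=\ell'$. Define
$$
\xi=v_y-rv,\qquad \mathcal K=\xi^2+v_t^2-v^2-\tfrac12v^4 .
$$
Up to the error in the equation,
\begin{equation}\label{mono}
h^2\partial_y(h^{-2}\mathcal K)-2\partial_t(\xi v_t)=-4r\xi^2+6U_Lv^2\xi-rv^4\le0 .
\end{equation}
The sign follows from \eqref{ricc}, since $9U_L^2\le4r^2$.

At $y=\eps$, \eqref{data} gives $\|\xi\|/h\la B_0/\eps$. By \eqref{data} and the frequency bound in \eqref{band}, $h^{-2}\av{v_t^2-v^2}\le\delta^{-o(1)}B_0^2$ there. Averaging \eqref{mono} and integrating in $y$, we get
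\begin{equation}\label{cone}
\av{\mathcal K}\le\delta^{-o(1)}h^2B_1^2,\qquad B_1^2=\eps^{-2}B_0^2+T^{-1/2}\sup_{[\eps,\ell']}\big(\|v\|^2+\|v_y\|^2\big).
\end{equation}

\smallskip\noindent
{\it Convexity.} Multiply the equation by $v$ and complete squares:
$$
\tfrac12(v^2)_{yy}-(vv_t)_t=2\big(v_y-\tfrac r2v\big)^2+\tfrac12(r^2-3U_L^2)v^2+\tfrac12v^2(v+3U_L)^2-\mathcal K .
$$
Also $S'(\eps)=2\av{v\xi+rv^2}\ge-\|\xi\|^2/r$. By \eqref{cone},
$$
\mathcal I:=\int_\eps^{\ell'}\Big(\|v_y-\tfrac r2v\|^2+(r^2-3U_L^2)S\Big)dy\le S'(\ell')+\delta^{-o(1)}B_1^2 .
$$

For $y\le c\min(1,L)$, we have $U_L\approx\sqrt2/y$ and $r\approx3/y$, so that $r^2-3U_L^2\ge y^{-2}$. Integrating $(v/\sqrt h)_y$ from this region gives $S\la\mathcal I$ on $[\eps,\ell']$. In the setting of (iii), $h\sim y$ for $1\le y\le D$, and the same integration gives $S(D)\lesssim D^2\mathcal I$.

By the equation and \eqref{win}, $\|v_y\|^2\le\eps^{-C}\mathcal I$ everywhere, and $\|v_y\|^2\la\mathcal I$ for $y\ge\ell_0$. So the last term of $B_1^2$ can be absorbed. Since $\delta^{-o(1)}\eps^{-2}B_0^2\ll B^2$, this proves everything except the second bound in \eqref{in1}.

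For that bound, \eqref{cone} gives $\|(v/h)_y\|\la\|v/h\|+B_1$. Apply Gronwall's lemma between $\eps$ and a sufficiently small $y=\delta^{o(1)}$. We get $\|a\|\la\cR$. The claim follows from \eqref{static} and \eqref{band}.
\end{proof}

\begin{proof}[Proof in case (b)]
Apply \eqref{jost} up to the inner distance $\ell'$. Let $\cZ$ denote the resulting supremum; in the setting of (ii), take the sum over both kinks. Put
$$
B_1=\eps^{-1}\big(P^{1/2}+D_1^{-1/2}(\cZ+A)\big).
$$
Near $y=\ell'$ we have $\pm w=(\partial_y+1+O(\delta^c))(u-U_\infty)$. In the inward coordinate, \eqref{jost} reads $\|\hat w'-r\hat w\|\la B_1$, where $r'=V+\kappa^2-r^2$. Comparison in this Riccati equation gives, at $y=\ell'$,
$$
\max\big(c/\ell',\ \kappa\tanh(\kappa D_1)\big)\le r\le\kappa+o(1).
$$

For $|\omega|\ge\frac12$, the static function $U_L-U_\infty$ contributes negligibly to $\hat w$. Using $\hat v''\approx(1-\omega^2)\hat v$, we get at $y=\ell'$
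$$
\|\hat v'-\varrho\hat v\|_{L^2(|\omega|\ge1/2)}\la B_1,\qquad \varrho=\frac{r-1+\omega^2}{1-r}\ge\frac c{\ell'} .
$$

For $|\omega|\le\frac12$, we use the interval $|y-\ell'|\le\frac1{10}\log(1/\delta)$, on which $\|v\|\la\cZ+A$. For $y\le\ell'$ this bound follows by integrating $w$ and using \eqref{static}. For $y\ge\ell'$ it comes from the other kink in the setting of (ii), and from $q_i$ in the setting of (iii). On this interval,
$$
\|\hat v''-(1-\omega^2)\hat v\|\le T^{-1/2}(\cZ+A).
$$
The equation is elliptic for $|\omega|\le\frac12$. Hence these frequencies contribute $O(B_1)$ to $\|v\|+\|v_y\|$ at $y=\ell'$.

Combining the two frequency ranges, we have at $y=\ell'$
$$
S'\ge\frac c{\ell'}S-\delta^{-o(1)}B_1^2,\qquad \|v_y\|\la\|v\|+B_1 .
$$
By \eqref{jost} and \eqref{static}, $\cZ^2\la S(\ell')+e^{-L}+B_1^2$, with $S$ summed over both kinks in the setting of (ii). So the term $\cZ$ in $B_1$ can be absorbed. This gives $S(\ell')\la\cR^2$, $\cZ\la\cR+e^{-L/2}$, and the last claim of the lemma.

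The quantities $Q$ and $\vt_t$ at the core are expressed through $w$ and $w_y$ by \eqref{Qsys}. This gives the second bound in \eqref{in1}. For the first bound there are two possibilities. If $L\le2D$, then $\ell'-\ell_0\le1$ and we propagate from $y=\ell'$. If $L>2D$, then $e^{-L}$ is negligible and $\cZ$ controls $v$ on $[\ell_0,\ell']$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{force}(ii)]
Near the midpoint, the functions $v$ attached to the two kinks agree up to sign, and up to the change of frame. The change of frame moves $U_L$ by $O(\delta^ce^{-L/2})$ there. The two inward directions are opposite. By \eqref{in1},
$$
|S_1'(L/2)+S_2'(L/2)|\le\delta^c\big(\cR^2+e^{-L}\big).
$$
Since $e^{-L}\lesssim A^2$, it follows that $\cR\lesssim B$. Now \eqref{in1} and \eqref{static} give $A^2\la e^{-L}+B^2$. Expanding the pressure around $U_L$ at $y=\ell$ gives $|\av{p_i^\inn}-p_L|\la AB+B^2$.
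\end{proof}

\begin{proof}[Proof of Proposition \ref{force}(iii)]
For $y\ge D-1$ on the near half of the gap, $U_L$ is negligible. Apply Lemma \ref{far} with $\Lambda=D^3$. By the last claim of Lemma \ref{inner}, the term $S(D)/D^3$ is absorbed by $S'(D)$. Summing over the kinks,
$$
D^3\sum_i\av{p_i^\inn}\ge\tfrac18\cR^2-CB^2+cD^{-8}\sum_i\int_D^\infty b\,\big(\|u_y\|^2+\|u\|^2\big)\,dy .
$$
Here $e^{-L}$ is negligible. By \eqref{in1} and \eqref{win}, the positive terms on the right control $\delta^{o(1)}A^2$.
\end{proof}

This completes the proof of Proposition \ref{force}, and with it those of Proposition \ref{liouville} and Theorem \ref{main}.

\end{document}
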